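\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\er}{{\Diamond}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Xx}{{\mathcal X}}
\newcommand{\Uu}{{\mathcal U}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\om}{{\omega}}
\newcommand{\Om}{{\Omega}}
\newcommand{\Ga}{{\Gamma}}
\newcommand{\La}{{\Lambda}}
\newcommand{\Si}{{\Sigma}}
\newcommand{\la}{{\lambda}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\p}{{\partial}}
\newcommand{\less}{{\smallsetminus}}
\newcommand{\Fix}{{\rm Fix}}
\newcommand{\fix}{{\rm fix}}
\newcommand{\Crit}{{\rm Crit}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\MS}{{\medskip}}
\newcommand{\NI}{{\noindent}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
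\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{subsection}

\newenvironment{itemlist}
 {\begin{list}{$\bullet$}{\setlength{\itemsep}{.5ex}\setlength{\leftmargin}{4ex}}}
 {\end{list}}

\title{The minimal number of Hamiltonian fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kuranishi regularization was created to prove the Arnold conjecture on arbitrary closed symplectic manifolds, and it established the homological form of the conjecture for nondegenerate maps. We determine what remains true without nondegeneracy. If the spherical classes of a closed $2n$-manifold have rank at least three, then for an open and dense set of symplectic forms the least number of fixed points of a smooth Hamiltonian diffeomorphism is $\lceil \min(N,n+1)/(n-1)\rceil$, where $N$ is the minimal Chern number. From dimension six on this number is one or two. We also find the least number for all monotone products of projective spaces. It is two for $S^2\times S^2$ and one for $\CP^1\times\CP^2$.
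\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\NI {\bf Historical Context:}
For a closed connected symplectic manifold $(M^{2n},\om)$, let $\fix(M,\om)$ be the least number of fixed points of a smooth Hamiltonian diffeomorphism. Arnold \cite{Ar} conjectured that $\fix(M,\om)$ is at least the least number $\Crit(M)$ of critical points of a function on $M$. Since $[\om]^n\ne0$, this would give at least $n+1$ fixed points. The conjecture holds for tori \cite{CZ}, for projective spaces \cite{Fo}, and for symplectically aspherical manifolds \cite{Fl1,Ho,RO}.

On a general manifold, multiply covered spheres obstruct the transversality needed for Floer homology. Fukaya--Ono \cite{FO} and Liu--Tian \cite{LT} overcame this by abstract regularization. The topological foundations of the Kuranishi approach were later worked out by McDuff--Wehrheim \cite{MW}, an algebraic version by Pardon \cite{Pa}, and refinements that detect torsion in \cite{AB,BX,Re}. The resulting forms of the Arnold conjecture count {\it nondegenerate} fixed points. Passing to a limit gives only $\fix(M,\om)\ge1$, which leaves the following question.

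\begin{quote}
{\it Once the moduli spaces are regularized, how many distinct fixed points does Floer theory force, and must a Hamiltonian diffeomorphism have any more?}
\end{quote}

\NI
The bounds of Floer \cite{Fl2}, Givental \cite{Giv} and Schwarz \cite{Sch} in the presence of spheres are often much weaker than the conjecture. Floer theory detects fixed points together with capping discs, and it cannot exclude that many of these are different cappings of one point.

In the negative direction, Buhovsky--Humili\`ere--Seyfaddini \cite{BHS} constructed Hamiltonian {\it homeomorphisms} with one fixed point whenever $n\ge2$. These are not smooth in general, since they exist on tori too. A smooth example with three fixed points on the quadric threefold, where $\Crit=4$, is obtained by perturbing an involution with fixed set $S^2\times S^2$; we recall it from \cite{OA}. Such a perturbation of a map of finite order leaves as many fixed points as a function on the fixed submanifold has critical points.

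\MS
\NI {\bf Aim of this paper:}
We show that the ambiguity of cappings is realized by smooth diffeomorphisms, and use this to answer the question for generic symplectic forms. Let $N\in\{1,2,\dots,\infty\}$ be the minimal Chern number. Thus $c_1(\pi_2(M))=N\Z$, and $N=\infty$ if $c_1$ vanishes on $\pi_2(M)$. Write $\ker c_1$ for the kernel of $c_1:\pi_2(M)\to\Z$, and for $n\ge 2$ put
$$
m(n,N):=\left\lceil \frac{\min(N,n+1)}{n-1}\right\rceil .
$$
This equals $1$ if $N<n$. Otherwise it equals $2$, except that $m(2,N)=3$ for $N\ge3$.

\begin{mainthm}\label{thm:A}
Let $(M,\om)$ be a closed connected symplectic manifold of dimension $2n\ge4$. If $\om(\ker c_1)$ is dense in $\R$, then
$$
\fix(M,\om)=m(n,N).
$$
If the image of $\pi_2(M)$ in $H_2(M;\Z)$ has rank at least three, then this equality holds on an open and dense subset of the space of symplectic forms on $M$.
\end{mainthm}

\begin{mainthm}\label{thm:B}
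Let $M=\CP^{n_1}\times\dots\times\CP^{n_r}$ have dimension at least four, and let $\om$ be the product of Fubini--Study forms with $[\om]=c_1$. Then
$$
\fix(M,\om)=\gcd(n_1+1,\dots,n_r+1).
$$
In particular, $S^2\times S^2$ has a smooth Hamiltonian diffeomorphism with exactly two fixed points, and $\CP^1\times\CP^2$ has one with exactly one fixed point.
\end{mainthm}

For a further family of examples, blow up any closed connected symplectic manifold of dimension $2n\geq4$ at three points, with small generic sizes. The lines in the three exceptional divisors have Chern number $n-1$, and their differences have rationally independent areas. So the blow-up has a Hamiltonian diffeomorphism with a single fixed point. Hence no refinement of regularization can improve the general bound $\fix(M,\om)\ge1$.

The new part of both theorems is the upper bound. The lower bound in Theorem~\ref{thm:B} is Floer's \cite{Fl2}. The one in Theorem~\ref{thm:A} holds for every $\om$ and follows from standard properties of the regularized Floer complex. We do not determine $\fix(M,\om)$ for the remaining symplectic forms.

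\MS
\NI {\bf Ideas and Challenges of Merging Fixed Points:}
Takens \cite{Ta} showed how to merge critical points of a function that lie on one connected level set. The action plays the role of the level for fixed points, but it is defined only up to the areas of spheres. After a change of cappings, all fixed points may therefore lie on the same level. As in \cite{BHS}, we then want to join them by an invariant one dimensional set and collapse it. To do so smoothly we must
\begin{itemlist}
\item[(a)] find cappings for which actions and indices match;
\item[(b)] find a model along an arc whose fixed points can be merged inside an arbitrarily thin neighbourhood of the arc;
\item[(c)] deform the diffeomorphism to this model without creating fixed points, although the deformation sweeps across essential spheres and so is not small;
\item[(d)] show that no further merging is possible.
\end{itemlist}

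\MS
\NI {\bf Key Notions and Results:}
\begin{itemlist}
\item[(a)] Definition~\ref{def:cluster} introduces {\bf clusters} of fixed points, and Theorem~\ref{thm:merge} states that every cluster can be merged into one point. Section~\ref{ss:clusters} constructs the clusters needed for Theorems~\ref{thm:A} and~\ref{thm:B}.
\item[(b)] The {\bf model} of Section~\ref{ss:model} is a chain of heteroclinic orbits that is invariant under a conformally symplectic contraction onto the arc. So any compactly supported change of the model can be made as thin as we like.
\item[(c)] The conditions on a cluster make the arcs between its points {\bf unobstructed} in the sense of Definition~\ref{def:unob}. Proposition~\ref{prop:arc} then realizes the model. All large deformations are supported in sets that the diffeomorphism displaces, and hence create no fixed points.
\item[(d)] An isolated fixed point accounts for at most $n-1$ even degrees of Floer homology modulo $2N$. This gives the lower bound in Proposition~\ref{prop:lower}, and is the only place where regularization enters.
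\end{itemlist}

\section{Clusters of fixed points}\label{s:cluster}

Throughout, $(M,\om)$ is closed and connected of dimension $2n\ge4$, and all maps are smooth. A statement holds {\it near} a set if it holds on some neighbourhood of it. In this section we state the merging theorem and deduce the main results.

\subsection{Action and index}\label{ss:index}

A Hamiltonian $H:[0,1]\times M\to\R$ generates an isotopy $\phi_t$ by $\om(X_H,\cdot)=-dH_t$. Each Hamiltonian diffeomorphism $\phi=\phi_1$ comes with a choice of such an isotopy, and for compositions we concatenate the isotopies.

A {\bf capped fixed point} $\bar x=(x,v)$ is a point $x\in\Fix(\phi)$ together with a disc $v$ bounded by the loop $\phi_t(x)$. Its {\bf action} is
$$
\Aa(\bar x)=\int_0^1H_t(\phi_t(x))\,dt-\int v^*\om .
$$
Let $\Sp^*\subset\Sp(2n)$ consist of the matrices without eigenvalue $1$. If $x$ is nondegenerate, a trivialization of $v^*TM$ turns $d\phi_t(x)$ into a path from the identity to $\Sp^*$. The {\bf index} $\mu(\bar x)$ is the Conley--Zehnder index of this path. We normalize it to be the Morse index when $x$ is a critical point of a $C^2$-small autonomous Hamiltonian and $v$ is constant. We use the following standard properties, see \cite{Sa}.
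\begin{itemlist}
\item[(I1)] The index is invariant under homotopies of paths with endpoint in $\Sp^*$.
\item[(I2)] The set $\Sp^*$ has two components, and the parity of the index determines the one in which a path ends.
\item[(I3)] The indices of two paths with the same endpoint differ by twice the class in $\pi_1(\Sp(2n))\cong\Z$ of the loop that they form.
\end{itemlist}
Adding a sphere $A\in\pi_2(M)$ to the capping has the effect
\begin{equation}\label{eq:recap}
\Aa(\bar x\#A)=\Aa(\bar x)-\om(A),\qquad \mu(\bar x\#A)=\mu(\bar x)-2c_1(A).
\end{equation}

\begin{defn}\label{def:cluster}
A nonempty set $\{x_1,\dots,x_k\}$ of nondegenerate fixed points is a {\bf cluster} if there are cappings $\bar x_i$ and an integer $\nu$ with
$$
\Aa(\bar x_1)=\dots=\Aa(\bar x_k),\qquad 2\nu<\mu(\bar x_i)<2\nu+2n\quad\text{for all } i .
$$
\end{defn}

\begin{defn}\label{def:mod}
Let $S\subset\Fix(\phi)$. A {\bf modification of $\phi$ away from $S$} is obtained by finitely many replacements of $\phi$ by $\psi\phi$ or $\phi\psi$, where $\psi$ is generated by a Hamiltonian that vanishes near $S$. It is {\bf admissible} if $S=\Fix(\phi)$ and the set of fixed points is unchanged.
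\end{defn}

At points of $S$ such a modification changes neither the germ of $\phi$ nor the actions and indices, since it only adds constant paths to the orbits. So the following theorem can be applied to several disjoint clusters in turn.

\begin{theorem}\label{thm:merge}
Let $\phi$ be a Hamiltonian diffeomorphism with finitely many fixed points, let $\Xx\subset\Fix(\phi)$ be a cluster, and put $S=\Fix(\phi)\less\Xx$. Then there is a modification of $\phi$ away from $S$ that has exactly one fixed point outside $S$.
\end{theorem}

\begin{proof}
Let $\Xx=\{x_1,\dots,x_k\}$, where we may assume $k\ge2$, and put $m_i=\mu(\bar x_i)-2\nu$. Section~\ref{ss:model} associates to these integers a symplectomorphism $g$ of $\R^{2n}$. It preserves a segment $\La$ and has nondegenerate fixed points $e_1,\dots,e_k\in\La$ of indices $m_1,\dots,m_k$.

Embed $\La$ in $M$ so that $e_i$ maps to $x_i$ and the image avoids $S$. By the isotropic neighbourhood theorem \cite{MS}, this extends to a symplectic embedding $j$ of a neighbourhood of $\La$. Since $m_i\equiv\mu(\bar x_i)$ modulo $2$, property (I2) and Lemma~\ref{le:germ} let us arrange $\phi j=jg$ near each $e_i$, with fixed points, actions and indices unchanged. By Proposition~\ref{prop:arc}, an admissible modification then achieves $\phi j=jg$ near the subsegment $\La'\supset\{e_1,\dots,e_k\}$ defined in \eqref{eq:segments}. Now Proposition~\ref{prop:collapse} replaces $\Xx$ by a single fixed point.
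\end{proof}

\subsection{Construction of clusters}\label{ss:clusters}

We will use Yorke's theorem \cite{Yo} in the following form: a vector field that is sufficiently $C^1$-small on a given compact region has no nonconstant closed orbit of period at most $1$ in that region.

\begin{prop}\label{prop:upper}
If $\om(\ker c_1)$ is dense in $\R$, then $\fix(M,\om')\le m(n,N)$ for all symplectic forms $\om'$ in a neighbourhood of $\om$.
\end{prop}

\begin{proof}
Choose a Morse function $H$ with critical points $x_1,\dots,x_r$, and functions $\beta_i$ with disjoint supports such that $\beta_i=1$ near $x_i$. After multiplying $H$ by a small constant, we find $\eta>0$ and a connected neighbourhood $\Uu$ of $\om$ with the following property. If $\om'\in\Uu$ and $|t_i|<\eta$, then the $x_i$ are the only fixed points of the time one map $\phi$ of $H+\sum t_i\beta_i$ with respect to $\om'$, they are nondegenerate, and with constant cappings their indices are the Morse indices ${\rm ind}(x_i)$. The class $c_1$ is the same for all $\om'\in\Uu$.

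Put $N'=\min(N,n+1)$, and choose $A_i\in\pi_2(M)$ with
$$
0\le {\rm ind}(x_i)-2c_1(A_i)\le 2N'-1 .
$$
By adding elements of $\ker c_1$ we can arrange $|\om(A_i)-H(x_i)|<\eta$. After shrinking $\Uu$, the same inequality holds for all $\om'\in\Uu$. Take $t_i=\om'(A_i)-H(x_i)$. By \eqref{eq:recap}, the points $x_i$ capped by $A_i$ all have action zero and index in $[0,2N'-1]$.

Let $m=m(n,N)$. Since $m(n-1)\ge N'$, the intervals
$$
\bigl[\,2a(n-1)-1,\;2(a+1)(n-1)-1\,\bigr],\qquad a=0,\dots,m-1,
$$
cover $[0,2N'-1]$. Each of them lies in $(2\nu,2\nu+2n)$ for $\nu=a(n-1)-1$. Hence $\Fix(\phi)$ is a disjoint union of at most $m$ clusters, and we apply Theorem~\ref{thm:merge} to each.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $\om(\ker c_1)$ is dense, then Propositions~\ref{prop:upper} and~\ref{prop:lower} give the equality for $\om$ and all nearby forms. Under the rank assumption, for every symplectic form the group $\ker c_1$ contains two classes that are independent in $H_2(M;\R)$. Adding an arbitrarily small closed form makes their areas rationally independent. So the forms for which $\om(\ker c_1)$ is dense are themselves dense.
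\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Here $N=\gcd(n_1+1,\dots,n_r+1)$, and $\fix(M,\om)\ge N$ by \cite{Fl2}; see also \cite{Giv,Sch}.

Consider $\CP^d$ with lines of area $d+1$. The flow of $\sum_{a=0}^d a|z_a|^2/|z|^2$ rotates the coordinate $z_a$ by $a/(d+1)$ of a full turn in unit time. So its time one map fixes only the coordinate points. At these points the linearized flow rotates each complex direction by a nonzero angle of less than a full turn. Hence by (I1) the $a$-th point, with constant capping, has index equal to its Morse index $2a$. Its action is $a$.

For the product of these flows on $M$, every fixed point thus has an integer action $a$ and index $2a$. There is a class $A$ with $\om(A)=c_1(A)=N$. After recapping by multiples of $A$, every fixed point has action $a$ and index $2a$ for some $a\in\{0,\dots,N-1\}$. The points with a given $a$ form a cluster, with $\nu=a-1$, because $n\ge2$. Now Theorem~\ref{thm:merge} gives $\fix(M,\om)\le N$.
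\end{proof}

\begin{rmk}\rm
On $S^2\times S^2$ we start from the half turn in both factors. One cluster consists of the two saddles of the Hamiltonian, and the other of its maximum and minimum. On $\CP^1\times\CP^2$ all six fixed points form one cluster, because the difference of the two line classes has area and Chern number $1$.
$\hfill\er$
\end{rmk}

\section{Local models}\label{s:local}

We first show that the germ at a nondegenerate fixed point can be prescribed, subject only to parity. We then construct the model along a segment and merge its fixed points.

\subsection{Changing the germ at a fixed point}

\begin{lemma}\label{le:germ}
Let $x$ be a nondegenerate fixed point of $\phi$. Let $g$ be the germ of a symplectomorphism fixing $x$, such that $dg(x)$ lies in the same component of $\Sp^*$ as $d\phi(x)$. Then there is $\psi$, generated by a Hamiltonian supported in an arbitrarily small neighbourhood of $x$, such that $\phi\psi=g$ near $x$, $\Fix(\phi\psi)=\Fix(\phi)$, and the actions and indices of $x$ are unchanged.
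\end{lemma}

\begin{proof}
Work in a Darboux chart with $x=0$. Choose a path $L_s$ in $\Sp^*$ from $d\phi(0)$ to $dg(0)$, and $c>0$ such that $|L_s^{-1}z-z|\ge2c|z|$ for all $s$ and $z$.

\MS\NI
{\bf Claim:} {\it Let $\chi$ be a symplectic germ fixing $0$, with $d\chi(0)$ sufficiently close to the identity in terms of $c$. Then $\chi$ is the germ of the time one map of an isotopy $\psi_t$ with $|\psi_t(z)-z|\le\frac c2|z|$, whose Hamiltonian vanishes at $0$ and has arbitrarily small support.}

\MS\NI
Write $\chi=e^{B}\chi'$, where $B\in\mathfrak{sp}(2n)$ is small and $\chi'$ is tangent to the identity. The germs $e^{tB}\chi'(tz)/t$ form a smooth symplectic isotopy from the identity to $\chi$. It is generated by functions $K_t$ with $K_t(0)=0$ and $dK_t(0)=0$, whose Hessian at $0$ has norm $|B|$. Fix a cutoff function $\beta$ that equals $1$ near $0$. Then the gradient of $\beta(z/r)K_t(z)$ is bounded by $(C|B|+o(1))|z|$ as $r\to0$, where $C$ depends only on $\beta$. The claim follows from Gronwall's inequality.

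\MS
Suppose that the derivative of $\phi$ at $0$ is one of the $L_s$, and take the support in the claim so small that $|\phi^{-1}(z)-z|\ge c|z|$ on it. Then $\psi_t(z)=\phi^{-1}(z)$ has only the solution $z=0$ there, and this solution is nondegenerate. So all $\phi\psi_t$ have the same fixed points as $\phi$. The indices of $x$ are unchanged by (I1), and its actions because the Hamiltonian vanishes at $0$.

Now take a fine subdivision $0=s_0<\dots<s_l=1$ and the germs $g_0=\phi$, $g_i=L_{s_i}$ for $0<i<l$, and $g_l=g$. Apply this argument successively to $\chi=g_i^{-1}g_{i+1}$.
\end{proof}

\subsection{The model along a segment}\label{ss:model}

Write points of $\R^{2n}=\R^2\times\R^{2n-2}$ as $(q,p,z)$, with symplectic form $\om_0=dq\wedge dp+\om_z$. We identify the $q$-axis with $\R$ and denote its integer points by $e_i=(i,0,0)$. Fix $k\ge2$ and integers $0<m_1,\dots,m_k<2n$, and consider the segments
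\begin{equation}\label{eq:segments}
\La'=[\tfrac12,k+\tfrac12]\;\subset\;\La=[0,k+1].
\end{equation}
Choose a smooth family $Q_q$ of quadratic forms on $\R^{2n-2}$ that is constant and nondegenerate near each integer $q$, and has Morse index $m_i-1$ at $q=i$ for $1\le i\le k$. Set
$$
G(q,p,z)=p\sin(\pi q)+Q_q(z).
$$
The critical points of $G$ are the $e_i$, $i\in\Z$. They are nondegenerate, and $e_1,\dots,e_k$ have Morse indices $m_1,\dots,m_k$. The flow of $G$ is complete. It preserves the $q$-axis, on which it moves all points other than the $e_i$ monotonically. Moreover, it commutes with the contractions
$$
S_\la(q,p,z)=(q,\la^2p,\la z),\qquad \la>0,
$$
because $S_\la$ multiplies both $\om_0$ and $G$ by $\la^2$.

Let $o$ be the midpoint of $\La$, and let $B$ be the closed ball that has $\La'$ as a diameter. The next lemma is an explicit case of the merging of critical points in \cite{Ta}.

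\begin{lemma}\label{le:takens}
There is a smooth function $\widetilde G$ that equals $G$ outside a compact subset of the interior of $B$, and whose only critical point in $B$ is $o$.
\end{lemma}

\begin{proof}
Let $\ell=\frac{k-1}2$, so that $B$ has radius $\ell+\frac12$. Choose smooth functions $f_1,f_2$ on $[0,\infty)$ with positive derivatives on $(0,\infty)$, such that $f_1-\ell$ and $f_2$ vanish to infinite order at $0$, and $f_1(r)=f_2(r)=r$ for $r\ge\ell+\frac14$. For $r>0$ and a unit vector $\theta=(\theta_1,\theta')\in\R\times\R^{2n-1}$ put
$$
h(o+r\theta)=o+\bigl(f_1(r)\theta_1,\,f_2(r)\theta'\bigr).
$$
This map sends the spheres about $o$ to strictly nested ellipsoids that fill the complement of the segment $[1,k]$. It is a diffeomorphism $\R^{2n}\less\{o\}\to\R^{2n}\less[1,k]$, and is the identity for $r\ge\ell+\frac14$. Hence $\widetilde G:=G\circ h$ has no critical points in $B\less\{o\}$.

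Since $G$ vanishes on the $q$-axis, $\widetilde G(o+r\theta)$ is the product of $f_2(r)$ with a smooth function on $[0,\infty)\times S^{2n-1}$. So all its Cartesian derivatives tend to zero as $r\to0$, and $\widetilde G$ extends smoothly over $o$ with a critical point there.
\end{proof}

Let $g_t$ and $\widetilde g_t$ be the flows of $\eps G$ and $\eps\widetilde G$, and put $g=g_1$, $\widetilde g=\widetilde g_1$. We fix $\eps>0$ so small that the following holds.
\begin{itemlist}
\item For $1\le i\le k$ the point $e_i$ is a nondegenerate fixed point of $g$, and the path $dg_t(e_i)$ has index $m_i$.
\item The Hamiltonian $\eps(\widetilde G-G)\circ g_t$, which generates $g_t^{-1}\widetilde g_t$, is supported in the interior of $B$ for $t\in[0,1]$.
\item The only fixed point of $\widetilde g$ in $B$ is $o$.
\end{itemlist}
The last property follows from Yorke's theorem on a slightly larger ball. We call $g$ the {\bf model} for the indices $m_1,\dots,m_k$. Although $\eps$ is now fixed, only the germ of $g$ along $\La'$ is needed to merge its fixed points.

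\begin{prop}\label{prop:collapse}
Let $\Fix(\phi)=S\sqcup\{j(e_1),\dots,j(e_k)\}$ be finite, where $j$ is a symplectic embedding of a neighbourhood of $\La$ with $j(\La)\cap S=\emptyset$. If $\phi j=jg$ near $\La'$, then some modification of $\phi$ away from $S$ has exactly one fixed point outside $S$.
\end{prop}

\begin{proof}
As $\la\to0$, the sets $S_\la(B)$ and $S_\la(g(B))=g(S_\la(B))$ shrink to $\La'$ and $g(\La')\subset\La$. So for small $\la$ the map $j_\la=jS_\la$ is a conformally symplectic embedding of $B\cup g(B)$ into $M\less S$, and $\phi j_\la=j_\la g$ on $B$.

Extend $\psi=j_\la g^{-1}\widetilde g\,j_\la^{-1}$ from $j_\la(B)$ to $M$ by the identity. It is generated by a Hamiltonian supported in $j_\la(B)$. Outside this set $\phi\psi=\phi$ has fixed point set $S$. On it, $\phi\psi=j_\la\widetilde g\,j_\la^{-1}$ has the single fixed point $j_\la(o)$.
\end{proof}

\section{Construction of invariant arcs}\label{s:arc}

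In this section $\phi$, the cluster $\{x_1,\dots,x_k\}$, the model $g$ and the embedding $j$ are as in the proof of Theorem~\ref{thm:merge}, after the application of Lemma~\ref{le:germ}. We use $j$ to identify a neighbourhood of $\La$ with a neighbourhood of the arc $\Ga=j(\La)$. Thus $g$ is a symplectic germ along $\Ga$ with
$$
g(\Ga)=\Ga,\qquad \Ga\cap\Fix(\phi)=\{x_1,\dots,x_k\},\qquad \phi=g\ \text{ near each } x_i .
$$

\subsection{Unobstructed arcs}\label{ss:unob}

Let $\Fr(M)\to M$ be the principal $\Sp(2n)$-bundle of symplectic frames. If $a$ is a symplectic embedding of a neighbourhood of a closed subarc $I\subset\Ga$, then the differentials $d(a\circ j)$ along $I$ form a path in $\Fr(M)$. We call it the {\bf framed path} of $a$ over $I$. The {\bf area} of a homotopy of paths in $\Fr(M)$ is the integral of $\om$ over its projection to $M$.

\begin{defn}\label{def:unob}
A closed subarc $I\subset\Ga$ is {\bf unobstructed} if $\phi=g$ near $\p I$, and the framed paths of $\phi$ and $g$ over $I$ are homotopic relative to the endpoints by a homotopy of area zero.
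\end{defn}

\begin{lemma}\label{le:unob}
\begin{enumerate}
\item An unobstructed arc $I$ remains unobstructed if $\phi$ is replaced by $\phi\psi$, resp.\ $\psi\phi$, where the Hamiltonian of $\psi$ vanishes near $\p I$, resp.\ near $\phi(\p I)$.
\item If $I'$ is unobstructed and $I\subset I'$ is a subarc such that $\phi=g$ near $I'\less{\rm int}\,I$, then $I$ is unobstructed.
\item The arc from $x_i$ to $x_{i+1}$ is unobstructed for each $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $K$ generates $\psi_t$ and $\gamma$ is a path from $x$ to $y$, then the homotopy $\psi_t(\gamma(s))$ has area
\begin{equation}\label{eq:flux}
\int_0^1\bigl(K_t(\psi_t(y))-K_t(\psi_t(x))\bigr)\,dt .
\end{equation}
This proves (1). In (2), the two framed paths over $I'$ have common initial and final parts. These can be cancelled by homotopies with one dimensional image, which have area zero.

For (3), let $I$ be the arc in question. Consider the framed paths over $I$ of the maps $g_t$ as $t$ runs from $1$ to $0$, followed by those of $\phi_t$ as $t$ runs from $0$ to $1$. They form a homotopy $U:I\times[0,1]\to\Fr(M)$ from the framed path of $g$ to that of $\phi$. Over the endpoint $x_i$ it is a closed loop, because $d\phi(x_i)=dg(x_i)$, and this loop covers the orbit of $x_i$. In a trivialization over the capping $v_i$ it becomes a loop in $\Sp(2n)$. By (I3) its class is $\frac12(\mu(\bar x_i)-m_i)=\nu$. The same holds at $x_{i+1}$, with the same $\nu$.

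Let $\rho$ be a loop in $\Sp(2n)$ of class $-\nu$, based at the identity, and replace $U(s,t)$ by $U(s,t)\rho(t)$. Then the two side loops bound discs in $\Fr(M)$ that cover $v_i$ and $v_{i+1}$. Attaching these discs gives a homotopy relative to the endpoints. The part coming from $g_t$ projects into $\Ga$ and has area zero. So by \eqref{eq:flux} the total area is
$$
\int v_i^*\om+\int_0^1\bigl(H_t(\phi_t(x_{i+1}))-H_t(\phi_t(x_i))\bigr)dt-\int v_{i+1}^*\om
=\Aa(\bar x_{i+1})-\Aa(\bar x_i)=0 . \qedhere
$$
\end{proof}

The main result of this section is the following.

\begin{prop}\label{prop:arc}
After an admissible modification, $\phi=g$ near $j(\La')$.
\end{prop}

We prove it by enlarging the set on which $\phi=g$, one short arc at a time.

\begin{lemma}\label{le:step}
Let $C\subset\Ga$ be a finite union of closed arcs with $\phi=g$ near $C$, and let $I\subset\Ga$ be a closed arc with $g(I)\cap I=\emptyset$. Suppose that either
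\begin{enumerate}
\item[(a)] $I\cap C$ is one endpoint of $I$, or
\item[(b)] $I\cap C=\p I$ and $I$ is unobstructed.
\end{enumerate}
Then after an admissible modification $\phi=g$ near $C\cup I$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:arc}]
Start with the union $C$ of small closed arcs around the $x_i$. The closure of $j(\La')\less C$ contains no fixed point of $g$, so we can divide it into finitely many arcs $I$ with $g(I)\cap I=\emptyset$. Add these to $C$ in order, using case (a) of Lemma~\ref{le:step}. This deals with the two outer parts of $j(\La')$, and with all but the last arc between $x_i$ and $x_{i+1}$.

The whole arc from $x_i$ to $x_{i+1}$ is unobstructed by Lemma~\ref{le:unob}~(3), and stays so under admissible modifications by (1). Hence the last arc is unobstructed by (2), and case (b) applies to it.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:step}]
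By Lemma~\ref{le:gen} we may assume that $Y=\phi(I)\cup g(I)$ is disjoint from $\phi(Y)$. We next find a homotopy relative to $I\cap C$ between the framed paths of $\phi$ and $g$, whose image $P\subset M$ satisfies $P\cap\phi(P)=\emptyset$.

In case (a), contract the first path along itself to the common endpoint, and then expand along the second. Here $P=Y$. In case (b), the arc $I$ is still unobstructed by Lemma~\ref{le:unob}~(1), so there is a homotopy of area zero. By Lemma~\ref{le:disc}, after a further admissible modification that does not change $\phi$ near $\Ga$, we can deform its projection relative to the boundary until it is disjoint from its image under $\phi$. This deformation lifts to $\Fr(M)$ and preserves the area.

Choose an open set $\Om\supset P$ with $\Om\cap\phi(\Om)=\emptyset$. In particular $\Om$ contains no fixed point. Lemma~\ref{le:isotopy} provides $\psi$, generated by a Hamiltonian with compact support in $\Om$, such that $\psi\phi=g$ near $C\cup I$. Suppose that $\psi\phi(y)=y$. If $\phi(y)$ were in $\Om$, then $y=\psi(\phi(y))$ would be in $\Om$ too, which is impossible. So $\phi(y)\notin\Om$, and hence $y=\phi(y)$. Thus $\psi\phi$ is an admissible modification.
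\end{proof}

It remains to prove the three lemmas used here. In them $C$ and $I$ are as in Lemma~\ref{le:step}.

\subsection{Isotopies of framed arcs}

The following is a relative case of Gromov's $h$-principle for subcritical isotropic embeddings, see \cite{EM}. We give the proof because we need to keep track of frames and area.

\begin{lemma}\label{le:isotopy}
Let $\Om\subset M$ be open. Suppose that the framed paths of $\phi$ and $g$ over $I$ are homotopic in $\Fr(M)|_\Om$ relative to $I\cap C$, and in case {\rm(b)} that the homotopy has area zero. Then there is $\psi$, generated by a Hamiltonian with compact support in $\Om$, such that $\psi\phi=g$ near $J:=C\cup I$.
\end{lemma}

\begin{proof}
We call a family of maps parametrized by $t\in[0,1]$ {\it standard} if it equals $\phi=g$ near $C$, equals $\phi$ for $t$ near $0$, and equals $g$ for $t$ near $1$. In case (a) we prolong all paths slightly past the free end of $I$.

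\MS\NI
{\bf Step 1:} {\it There is a standard family $a_t$ of symplectic embeddings of a neighbourhood of $J$ with $a_t(I)\subset\Om$, such that in case {\rm(b)} the homotopy $a_t|_I$ has area zero.}

\MS\NI
We may assume that the given homotopy projects to a standard family $c_t:J\to M$, and that its frames are those of $\phi$ or $g$ in the region where $c_t$ is prescribed. In that region the $c_t$ are embeddings. The equation $c_t(s)=c_t(s')$ has three parameters and $\p_sc_t(s)=0$ has two, while $\dim M\ge4$. So after a small perturbation over $I$, relative to that region, all $c_t$ are embeddings. The frames can be carried along, and the area does not change.

The first vector of the frame and $\p_sc_t$ are two nowhere vanishing sections of the pullback of $TM$ to the square $I\times[0,1]$. They agree in the prescribed region. Since $S^{2n-1}$ is $2$-connected, they are homotopic relative to it. Lifting this homotopy, we may assume that the first vector of the frame is $\p_sc_t$.

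Now extend $c_t$ to a standard family of embeddings $a'_t$ of a neighbourhood of $J$, whose differentials along the axis are these frames. The closed form $(a'_t)^*\om-\om_0$ vanishes at the points of the axis, and vanishes identically in the prescribed region. Integration along the contraction $(q,p,z)\mapsto(q,\tau p,\tau z)$ gives a primitive with the same two properties. So Moser's argument corrects $a'_t$ to a standard family $a_t$ of symplectic embeddings with $a_t|_J=c_t$.

\MS\NI
{\bf Step 2:} {\it In case {\rm(b)} we can arrange that the area $\sigma(t)$ swept out by $a_\tau(I)$, $0\le\tau\le t$, vanishes for all $t$.}

\MS\NI
By Step 1 the function $\sigma$ has compact support in $(0,1)$. For a curve $w$ in $\R^{2n-2}$ with compact support in the interior of $I$, the map
$$
T_w(q,p,z)=\bigl(q,\;p-\om_z(\dot w(q),z),\;z+w(q)\bigr)
$$
is symplectic and is the identity near $C$. It takes the axis to the graph $(q,0,w(q))$, and the linear homotopy from the axis to this graph has area $\frac12\int\om_z(\dot w,w)\,dq$.

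Choose functions $\xi,\eta$ with compact support in the interior of $I$ and $\int\eta\,\dot\xi\,dq=-1$. By letting them oscillate rapidly we can make them arbitrarily $C^0$-small. Let $\kappa$ have compact support in $(0,1)$ and equal $1$ on the support of $\sigma$. Put $w_t=(\kappa(t)\xi,\sigma(t)\eta)$ in the first symplectic coordinate plane of $\R^{2n-2}$. Then $a_tT_{w_t}$ is a standard family of symplectic embeddings defined near $J$, and it maps $I$ into $\Om$. By Stokes' theorem, the area that it sweeps out up to time $t$ is
$$
\sigma(t)+\kappa(t)\sigma(t)\int\eta\,\dot\xi\,dq=0 .
$$

\MS\NI
{\bf Step 3:} {\it The family $a_t$ is induced by a Hamiltonian with compact support in $\Om$.}

\MS\NI
The components of $J$ are contractible. So the symplectic vector field $(\p_ta_t)\circ a_t^{-1}$ has a Hamiltonian $K_t$ near $a_t(J)$, which is locally constant near $a_t(C)$. We can choose $K_t$ to vanish there. Indeed, the only constraint arises in case (b), where the values at the two ends of $a_t(I)$ differ by $\sigma'(t)=0$.

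Multiply $K_t$ by a smooth family of cutoff functions that equal $1$ near $a_t(I)$ and have small support in $\Om$. The product still equals $K_t$ near $a_t(J)$. Hence its flow satisfies $\psi_ta_0=a_t$ near $J$, and we take $\psi=\psi_1$.
\end{proof}

\subsection{General position}

Let $Z\subset M$ be closed. A {\bf perturbation of $\phi$ off $Z$} is a map $\phi\chi$, where $\chi$ is generated by a sufficiently $C^\infty$-small Hamiltonian supported in a given compact subset of $M\less(Z\cup\Fix(\phi))$. It is an admissible modification, since $\phi$ moves each point of that compact set by a definite distance. Note that neither $I$ nor $g(I)$ contains a fixed point of $\phi$, because the $x_i$ are fixed by $g$ while $g(I)\cap I=\emptyset$.

\begin{lemma}\label{le:gen}
After perturbations of $\phi$ off $C$, the set $Y=\phi(I)\cup g(I)$ is disjoint from $\phi(Y)$, and there is an interior point $y_0$ of $I$ with $\phi(y_0),\phi^2(y_0)\notin\Ga$.
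\end{lemma}

\begin{proof}
Since $\phi(g(I))\cap\phi(I)=\emptyset$ by injectivity, the first assertion amounts to
$$
\phi(I)\cap I=\emptyset,\qquad \phi(g(I))\cap g(I)=\emptyset,\qquad \phi^2(I)\cap g(I)=\emptyset .
$$
These conditions are open, so we may arrange them one after another. A failure of any of them is a solution of $2n$ equations in two real parameters. At distinct points outside $C\cup\Fix(\phi)$, the values of $\chi$ can be varied independently and in all directions. So by compactness and Sard's theorem, it suffices to check that every solution involves the value of $\phi$ at such a point.

No point involved is fixed. A solution $\phi(y)\in I$ with $y\in I\cap C$ would give $g(y)\in I$, which is impossible. The same argument applies to $g(I)$. Finally, let $y\in I$ and $\phi^2(y)\in g(I)$. The points $y$ and $\phi(y)$ are distinct. If both were in $C$, then $g^2(y)\in g(I)$, which is again impossible.

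For the second assertion, take any interior point $y_0$, and perturb first near $y_0$ and then near $\phi(y_0)$.
\end{proof}

\begin{lemma}\label{le:disc}
Suppose that we are in case {\rm(b)} and that the conclusions of Lemma~\ref{le:gen} hold. Let $u:D=I\times[0,1]\to M$ be a homotopy relative to the endpoints from $\phi|_I$ to $g|_I$. Then, after perturbations of $\phi$ off $\Ga$, the map $u$ is homotopic relative to $\p D$ to a map $u'$ with $u'(D)\cap\phi(u'(D))=\emptyset$.
\end{lemma}

\begin{proof}
We have $u(\p D)=Y$, and this set contains no fixed point. Make $u$ generic relative to $\p D$. Then $u({\rm int}\,D)$ avoids the one dimensional set $Y\cup\Ga\cup\phi^{-1}(\Ga)\cup\Fix(\phi)$. Consider the compact set
$$
\Si=\bigl\{(a,b)\in D\times D\ \big|\ u(a)=\phi(u(b))\bigr\}.
$$
It misses the diagonal, and it misses $\p D\times\p D$ because $Y\cap\phi(Y)=\emptyset$. By multijet transversality, $\Si$ therefore lies in ${\rm int}\,D\times{\rm int}\,D$ and is cut out transversely, with dimension $4-2n$. For $n\ge3$ it is empty and we are done.

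Let $n=2$. Then $\Si$ is finite, and its cardinality is unchanged by small perturbations of $u$ and $\phi$. We remove its points one at a time by pushing them off the boundary of $\phi\circ u$, as in the usual finger move.

Fix $(a,b)\in\Si$. Since $u(a)\ne u(b)$, a perturbation of $\phi$ near $u(a)$ keeps this pair in place, and we can choose it so that $\phi(u(a))\notin u(D)$. This is an open condition. Doing so for all pairs gives $\pr_1(\Si)\cap\pr_2(\Si)=\emptyset$.

Let $b_0=(y_0,0)\in\p D$. Since $\phi(y_0)\notin\Ga$, no other boundary point has the same image as $b_0$. Make $u$ generic once more. Then $u$ is an immersion on ${\rm int}\,D$ and at $b_0$, it has only countably many double points in ${\rm int}\,D$, and neither $b$ nor $b_0$ is a double point. So we can join $b$ to $b_0$ by an embedded arc $\beta$ that avoids the double points and $\pr_1(\Si)$, and meets $\p D$ only at $b_0$, transversely. The arc $\alpha=\phi(u(\beta))$ starts at $u(a)$. It is disjoint from $u(\beta)$, from $\Ga$ and from $\Fix(\phi)$.

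Perturb $\phi$ near $\alpha$, and away from $u(\beta)$, so that the arc $\phi(\alpha)$ misses the two dimensional set $u(D)$. This changes neither $\alpha$ nor the pair $(a,b)$. We also have $\phi(\alpha)\cap\alpha=\phi(\alpha\cap u(\beta))=\emptyset$. Hence every small neighbourhood $V$ of $\alpha$ satisfies
\begin{equation}\label{eq:V}
\phi(V)\cap\bigl(V\cup u(D)\bigr)=\emptyset .
\end{equation}
The map $\phi\circ u$ embeds a neighbourhood of $\beta$, and sends no other points of $D$ close to $\alpha$. So we can take for $V$ a tubular neighbourhood, diffeomorphic to $\R^4$, in which $\phi(u(D))$ is a standard closed half plane. Then both $V$ and $V\less\phi(u(D))$ are contractible.

Let $\Delta$ be a small disc around $a$. Then $u$ maps $\Delta$ into $V$ and $\p\Delta$ into $V\less\phi(u(D))$. Define $u'$ by replacing $u|_\Delta$ with a map into $V\less\phi(u(D))$ that agrees with $u$ near $\p\Delta$. It is homotopic to $u$ relative to $\p D$. The equation $u'(a')=\phi(u'(b'))$ has no solution with $b'\in\Delta$ by \eqref{eq:V}. By construction it has none with $a'\in\Delta$ and $b'\notin\Delta$. Thus $(a,b)$ has been removed from $\Si$ and no point has been added. The lemma follows by induction.
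\end{proof}

This completes the proof of Theorem~\ref{thm:merge}.

\section{The lower bound}\label{s:lower}

\subsection{Global and local Floer homology}

We quote two results. Coefficients are rational, and cappings are identified if they differ by a sphere on which $\om$ and $c_1$ vanish.

\begin{itemlist}
\item[(F1)] (\cite{FO,LT}; see also \cite{Pa}.) A nondegenerate Hamiltonian has a Floer complex graded by $\mu$. Its chains are the formal sums of capped fixed points with finitely many terms above each action level. Its homology is $H_*(M;\Q)$ with Novikov coefficients, and so is nonzero in degrees $0,2,\dots,2n$. Each coefficient of the differential is the virtual count of a compactified space of Floer trajectories. It vanishes if this space is empty, and is the ordinary signed count if the space consists of regular unbroken trajectories without bubbles.

\item[(F2)] (\cite[\S3]{Gi} and \cite[\S\S3--4]{GG}, whose arguments apply over any field.) An isolated capped fixed point $\bar x$ has a local Floer homology $HF^{\rm loc}_*(\bar x)$. It is computed from the orbits and trajectories of a small nondegenerate perturbation that lie in an isolating neighbourhood of the orbit of $x$. Let $2d$ be the algebraic multiplicity of the eigenvalue $1$ of $d\phi(x)$. Then $HF^{\rm loc}_*(\bar x)$ is the local Morse homology of an isolated critical point of a function on $\R^{2d}$, up to a shift in degree which is even if $d=n$. This local Morse homology lies in a single degree if the point is a local extremum, and in degrees $1,\dots,2d-1$ otherwise.
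\end{itemlist}

\begin{lemma}\label{le:even}
The group $HF^{\rm loc}_*(\bar x)$ is nonzero in at most $n-1$ even degrees.
\end{lemma}

\begin{proof}
This is clear if it lies in a single degree, since $n\ge2$. Otherwise, if $d<n$ it lies in at most $2n-3$ consecutive degrees, and if $d=n$ it lies in an even translate of $\{1,\dots,2n-1\}$. Each of these sets contains at most $n-1$ even integers.
\end{proof}

\subsection{Counting degrees}

The comparison of local and global Floer homology in the next proof is standard. We include it because the areas of spheres need not form a discrete group.

\begin{prop}\label{prop:lower}
Every closed connected symplectic manifold of dimension $2n\ge4$ satisfies $\fix(M,\om)\ge m(n,N)$.
\end{prop}

\begin{proof}
Let $\phi$ have finitely many fixed points, and choose disjoint isolating neighbourhoods of their orbits in $S^1\times M$. By Gromov compactness there is $\delta>0$ such that, for all sufficiently small perturbations of the Hamiltonian and the almost complex structure, every Floer trajectory of energy less than $\delta$ has no bubbles and stays in one of these neighbourhoods. Choose a nondegenerate perturbation for which these trajectories are regular.

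Each generator of the Floer complex is close to a capped fixed point of $\phi$, whose action we call the {\it level} of the generator. We may assume that levels and actions differ by less than $\delta/4$. By (F1) the differential is then $\p=\p_0+\p_1$, where $\p_0$ is the sum of the local differentials and preserves the level, while $\p_1$ lowers the level by at least $\delta/2$.

Suppose that $HF^{\rm loc}_l(\bar x)=0$ for all capped fixed points $\bar x$ of $\phi$. Then there is a level preserving map $K$ of degree one with $\p_0K+K\p_0=1$ in degree $l$. So in this degree $\p K+K\p=1-R$, where $R$ lowers the level by at least $\delta/2$ and maps cycles to cycles. For a cycle $c$ of degree $l$, the series $c'=\sum_{i\ge0}R^ic$ converges to a cycle, and $c=(1-R)c'=\p Kc'$. Hence Floer homology vanishes in degree $l$.

By (F1), each of the degrees $0,2,\dots,2n$ therefore occurs in some $HF^{\rm loc}_*(\bar x)$. These degrees represent $\min(N,n+1)$ different classes modulo $2N$, where for $N=\infty$ no reduction is made. A change of capping shifts $HF^{\rm loc}_*$ by a multiple of $2N$. So by Lemma~\ref{le:even} each fixed point accounts for at most $n-1$ of these classes, and $\phi$ has at least $m(n,N)$ fixed points.
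\end{proof}

\begin{rmk}\rm
The examples of Theorems~\ref{thm:A} and~\ref{thm:B} are consistent with the nondegenerate Arnold conjecture. At a merged fixed point the diffeomorphism is tangent to the identity to infinite order, and a generic perturbation splits this point into many. If $N<n$ in Theorem~\ref{thm:A}, the whole Floer homology of $M$ comes from the different cappings of this one point.
$\hfill\er$
\end{rmk}

\begin{thebibliography}{BHS}

\bibitem[AB]{AB} M. Abouzaid and A. J. Blumberg, Arnold conjecture and Morava K-theory, arXiv:2103.01507.

\bibitem[Ar]{Ar} V. I. Arnold, {\it Mathematical Methods of Classical Mechanics}, Appendix 9, Springer, 1978.

\bibitem[BX]{BX} S. Bai and G. Xu, Arnold conjecture over integers, arXiv:2209.08599.

\bibitem[BHS]{BHS} L. Buhovsky, V. Humili\`ere and S. Seyfaddini, A $C^0$ counterexample to the Arnold conjecture, {\it Invent. Math.} {\bf 213} (2018), 759--809.

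\bibitem[CZ]{CZ} C. Conley and E. Zehnder, The Birkhoff--Lewis fixed point theorem and a conjecture of V. I. Arnold, {\it Invent. Math.} {\bf 73} (1983), 33--49.

\bibitem[EM]{EM} Y. Eliashberg and N. Mishachev, {\it Introduction to the $h$-Principle}, Amer. Math. Soc., 2002.

\bibitem[Fl1]{Fl1} A. Floer, Cuplength estimates on Lagrangian intersections, {\it Comm. Pure Appl. Math.} {\bf 42} (1989), 335--356.

\bibitem[Fl2]{Fl2} A. Floer, Symplectic fixed points and holomorphic spheres, {\it Comm. Math. Phys.} {\bf 120} (1989), 575--611.

\bibitem[Fo]{Fo} B. Fortune, A symplectic fixed point theorem for $\CP^n$, {\it Invent. Math.} {\bf 81} (1985), 29--46.

\bibitem[FO]{FO} K. Fukaya and K. Ono, Arnold conjecture and Gromov--Witten invariant, {\it Topology} {\bf 38} (1999), 933--1048.

\bibitem[Gi]{Gi} V. L. Ginzburg, The Conley conjecture, {\it Ann. of Math.} {\bf 172} (2010), 1127--1180.

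\bibitem[GG]{GG} V. L. Ginzburg and B. Z. G\"urel, Local Floer homology and the action gap, {\it J. Symplectic Geom.} {\bf 8} (2010), 323--357.

\bibitem[Giv]{Giv} A. Givental, A symplectic fixed point theorem for toric manifolds, in {\it The Floer Memorial Volume}, Birkh\"auser, 1995, 445--481.

\bibitem[Ho]{Ho} H. Hofer, Lusternik--Schnirelman-theory for Lagrangian intersections, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 5} (1988), 465--499.

\bibitem[LT]{LT} G. Liu and G. Tian, Floer homology and Arnold conjecture, {\it J. Differential Geom.} {\bf 49} (1998), 1--74.

\bibitem[MS]{MS} D. McDuff and D. Salamon, {\it Introduction to Symplectic Topology}, third edition, Oxford Univ. Press, 2017.

\bibitem[MW]{MW} D. McDuff and K. Wehrheim, The topology of Kuranishi atlases, arXiv:1508.01844.

\bibitem[OA]{OA} OpenAI, Three fixed points on the symplectic quadric threefold, preprint, 2026. (Cited from memory; not used in the proofs.)

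\bibitem[Pa]{Pa} J. Pardon, An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves, {\it Geom. Topol.} {\bf 20} (2016), 779--1034.

\bibitem[Re]{Re} S. Rezchikov, Integral Arnol'd conjecture, arXiv:2209.11165.

\bibitem[RO]{RO} Y. Rudyak and J. Oprea, On the Lusternik--Schnirelmann category of symplectic manifolds and the Arnold conjecture, {\it Math. Z.} {\bf 230} (1999), 673--678.

\bibitem[Sa]{Sa} D. Salamon, Lectures on Floer homology, in {\it Symplectic Geometry and Topology}, IAS/Park City Math. Ser. 7, Amer. Math. Soc., 1999, 143--229.

\bibitem[Sch]{Sch} M. Schwarz, A quantum cup-length estimate for symplectic fixed points, {\it Invent. Math.} {\bf 133} (1998), 353--397.

\bibitem[Ta]{Ta} F. Takens, The minimal number of critical points of a function on a compact manifold and the Lusternik--Schnirelman category, {\it Invent. Math.} {\bf 6} (1968), 197--244.

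\bibitem[Yo]{Yo} J. A. Yorke, Periods of periodic solutions and the Lipschitz constant, {\it Proc. Amer. Math. Soc.} {\bf 22} (1969), 509--512.

\end{thebibliography}

\end{document}
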